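\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}\newcommand{\bH}{\mathbf H}\newcommand{\PP}{\mathbf P}
\newcommand{\Kb}{\overline K}\newcommand{\rk}{\operatorname{rank}}

\title[Degenerations and weight--monodromy]{Degenerations in characteristic zero and the weight--monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the weight--monodromy conjecture for every smooth projective variety over a $p$-adic field that degenerates, in characteristic zero, to a normal crossing variety whose strata have Chow motives generated by surfaces. Nothing is assumed about $p$ or about the reduction modulo $p$. In particular, the conjecture holds for every Calabi--Yau threefold with a large complex structure limit, and for every threefold that degenerates to a union of uniruled threefolds. It also holds for all deformations of a variety with finite dimensional motive. Hence Kimura's conjecture over $\mathbb C$ implies the weight--monodromy conjecture.
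\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Frobenius weights can often replace Hodge theory in the study of $\ell$-adic cohomology. Esnault and Kerz \cite{EK21} and Li \cite{Li26} use them in this way to prove that cohomology jump loci are linear. Weights do not, however, supply polarizations. This is the obstacle to Deligne's weight--monodromy conjecture, which Esnault and Kerz take up in \cite{EK23}.

Let $K$ be a finite extension of $\Q_p$, let $\ell\ne p$, and let $X/K$ be smooth and projective. The space $H^n(X_{\Kb},\overline\Q_\ell)$ carries a filtration $W$ by Frobenius weights and a nilpotent monodromy operator $N$. We suppress Tate twists. The conjecture asserts that
\[
N^a:\mathrm{gr}^W_{n+a}H^n(X_{\Kb},\overline\Q_\ell)\longrightarrow \mathrm{gr}^W_{n-a}H^n(X_{\Kb},\overline\Q_\ell)
\]
is bijective for all $n$ and all $a\ge0$. It is insensitive to finite extensions of $K$, so it is a statement about $X_{\Kb}$. We give criteria for it that involve only complex geometry. Fix an isomorphism $\Kb\simeq\mathbb C$.

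\medskip
\noindent\textbf{Degenerations.}
A \emph{family} is a surjective morphism $\mathcal X\to C$ with connected fibres from a smooth projective variety to a smooth projective connected curve over $\Kb$. A fibre is \emph{semistable} if it is a reduced simple normal crossing divisor. Its \emph{strata} are its components and the connected components of their intersections. We say that $X$ \emph{degenerates to} a fibre $\mathcal X_s$ if $X_{\Kb}$ is connected to a smooth fibre of the same family by a chain of smooth projective deformations.

A Chow motive with rational coefficients is \emph{generated by surfaces} if it is a summand of a finite sum of Tate twists of motives of products of smooth projective surfaces. Examples are the motives of curves, surfaces, abelian varieties, smooth projective toric varieties, flag varieties and uniruled threefolds.

\begin{theorem}\label{thm:main}
Suppose that $X$ degenerates to a semistable fibre all of whose strata have motives generated by surfaces. Then $X$ satisfies the weight--monodromy conjecture for every $\ell\neq p$.
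\end{theorem}

\medskip
\noindent\textbf{Threefolds.}
In dimension three only the components of the degenerate fibre matter. Consider a degeneration of threefolds with trivial canonical bundle. Let $N_s$ be the logarithm of the unipotent part of its topological monodromy on $H^3$, and let $F^3_{\lim}$ be the limit Hodge line. The degeneration is \emph{at infinite distance} if $N_sF^3_{\lim}\ne0$; see \cite{Wan97}. This holds whenever $N_s^2\ne0$, and in particular at a large complex structure limit, where $N_s^3\ne0$.

\begin{theorem}\label{thm:three}
A smooth projective threefold $X/K$ satisfies the weight--monodromy conjecture for every $\ell\ne p$ in each of the following cases.
\begin{enumerate}
\item $X$ degenerates to a semistable fibre with uniruled components.
\item $X$ has trivial canonical bundle and has a degeneration at infinite distance.
\end{enumerate}
\end{theorem}

\medskip
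\noindent\textbf{Finite dimensional motives.}
Kimura \cite{Kim05} and O'Sullivan conjecture that every Chow motive is finite dimensional.

\begin{theorem}\label{thm:kimura}
Suppose that $X_{\Kb}$ is deformation equivalent to a variety with finite dimensional Chow motive. Then $X$ satisfies the weight--monodromy conjecture for every $\ell\ne p$. In particular, Kimura's conjecture over $\mathbb C$ implies the weight--monodromy conjecture over all $p$-adic fields.
\end{theorem}

The proofs have three steps. We first specialize $\ell$-adic cohomology over $\overline{\mathbf F}_p$ to a Weil cohomology $\bH$ that satisfies the Hodge--Riemann inequalities. Composing with nearby cycles gives a cohomology theory over $\Kb$ for which the analogue of the conjecture always holds. Its Betti numbers are at least the usual ones, and when they are equal we call the variety \emph{tight}. Tight varieties satisfy the conjecture itself. Finally, we express tightness as the vanishing of one algebraic class and carry this vanishing from a degenerate fibre to the smooth fibres.

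We do not prove the conjecture in general. It would suffice to show that every variety is tight, but our method gives nothing new for a rigid variety whose motive is not understood.

\medskip
\noindent\textbf{Relation to earlier work.}
In equal characteristic the conjecture is due to Deligne \cite{Del80} and Ito \cite{Ito05a}. In mixed characteristic it is known in dimension at most two \cite{RZ82,Jon96}, for $p$-adically uniformized varieties \cite{Ito05b}, for set theoretic complete intersections in toric varieties \cite{Sch12} and in abelian varieties \cite{Wea20}, and for hyper-K\"ahler varieties \cite{IZ26}. The results of \cite{Ito04} on threefolds and those of \cite{Wide26} impose conditions on the special fibre.

That positivity on the special fibre implies the conjecture goes back to M.~Saito \cite{Sai88} and to Guill\'en and Navarro Aznar \cite{GN90}. Bloch, Gillet and Soul\'e \cite{BGS97} use this argument under the standard conjectures. Lemma~\ref{lem:kahler} is a form of it, and the algebra $B(\mathcal Y)$ of Section~\ref{sec:nearby} is modelled on \cite{BGS97}. A cohomology theory with the kind of real structure carried by $\bH$ is predicted in \cite[\S9]{Sch18}. Deducing positivity from hard Lefschetz on projective bundles is an idea of Bloch and Gieseker \cite{BG71}. Motivated classes are due to Andr\'e \cite{And96}, and the invariant theory in Theorem~\ref{thm:real} follows the pattern of \cite{PS85,Sze07}.

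\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} contains the linear algebra. Section~\ref{sec:pos} constructs $\bH$. Section~\ref{sec:nearby} treats nearby cycles and tight motives. Section~\ref{sec:deg} proves the three theorems and gives examples.

\section{Preliminaries on Lefschetz modules}\label{sec:prelim}

\subsection{The Hodge form}
A \emph{Lefschetz module of dimension $d$} is a finite dimensional graded vector space $V$ over a field of characteristic zero with two structures. The first is a perfect graded symmetric pairing $\langle\,,\rangle$ between $V^n$ and $V^{2d-n}$. The second is a self-adjoint operator $L$ of degree two such that $L^j:V^{d-j}\to V^{d+j}$ is bijective for all $j\ge0$.

Let $\Lambda$ be the lowering operator of the resulting representation of $\mathfrak{sl}_2$, in which $V^n$ has weight $n-d$. The Weyl element $w$ acts by
\[
w(L^ix/i!)=(-1)^iL^{j-i}x/(j-i)!\qquad(x\in V^{d-j}\text{ primitive}).
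\]
The \emph{Hodge form} on $V^n$ is
\[
b(x,y)=(-1)^{n(n-1)/2}\langle x,wy\rangle .
\]
It is nondegenerate and $(-1)^n$-symmetric. On a tensor product, $w$ acts as $w\otimes w$ and the sign above absorbs the Koszul sign. Hence
\begin{equation}\label{eq:mult}
b(x\otimes x',y\otimes y')=b(x,y)\,b(x',y').
\end{equation}

\begin{definition}
Let $\mathbf R$ be a real closed field and let $\mathbf C=\mathbf R(i)$. A Lefschetz module over $\mathbf C$ is \emph{polarized} by a graded antilinear operator $J$ if $J$ commutes with $L$, if $J^2=(-1)^n$ on $V^n$, if $\langle Jx,Jy\rangle=\overline{\langle x,y\rangle}$, and if the Hermitian form $(x,y)=b(x,Jy)$ is positive definite.
\end{definition}

The complex cohomology of a smooth projective complex variety is polarized by complex conjugation composed with the inverse Weil operator.

\subsection{Restriction and Gysin maps}

\begin{lemma}\label{lem:kahler}
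Let $C^0,C^1,C^2$ be polarized modules of dimensions $d,d-1,d-2$. Let $\rho:C^j\to C^{j+1}$ be graded maps commuting with $L$ and $J$, and let $\gamma$ be their transposes for $\langle\,,\rangle$. Suppose that $\rho^2=0$ and that $\rho\gamma+\gamma\rho=0$ on $C^1$.
\begin{enumerate}
\item The subquotient $\ker(\rho|_{C^0})/\gamma\rho C^0$ is a polarized module of dimension $d$.
\item If $z\in C^0$ satisfies $\gamma\rho z=0$, then $\rho(z-\gamma u)=0$ for some $u\in C^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\dagger$ for the Hermitian adjoint. The definition of $b$ gives $\rho^\dagger=w^{-1}\gamma w$ and $\gamma^\dagger=-w^{-1}\rho w$. Both $\rho$ and $\gamma$ are highest weight vectors of weight one. Therefore $\rho^\dagger=[\Lambda,\gamma]$ and $\gamma^\dagger=-[\Lambda,\rho]$. Applying $\operatorname{ad}\Lambda$ to the two hypotheses gives
\begin{equation}\label{eq:kahler}
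\rho\gamma^\dagger+\gamma^\dagger\rho=0\ \text{ on }C^0,\qquad
\rho\rho^\dagger+\rho^\dagger\rho=\gamma\gamma^\dagger+\gamma^\dagger\gamma\ \text{ on }C^1 .
\end{equation}
Thus an element of $C^1$ is killed by $\rho$ and $\rho^\dagger$ if and only if it is killed by $\gamma$ and $\gamma^\dagger$.

(1) We have $\rho\gamma\rho=-\gamma\rho^2=0$, and $\gamma\rho C^0$ pairs to zero with $\ker\rho$ under $\langle\,,\rangle$. Let $x\in\ker\rho$ be Hermitian orthogonal to $\gamma\rho C^0$, and put $y=\gamma^\dagger x$. Then $\rho^\dagger y=0$, and $\rho y=0$ by \eqref{eq:kahler}. Hence $\gamma y=0$ and $(y,y)=(\gamma y,x)=0$. The orthogonal complement of $\gamma\rho C^0$ in $\ker\rho$ is therefore $\ker\rho\cap\ker[\Lambda,\rho]$. This space is stable under $J$. It is also stable under $\mathfrak{sl}_2$, since the span of $\rho$ and $[\Lambda,\rho]$ is. So it is polarized.

(2) Choose $u$ such that $z'=z-\gamma u$ is orthogonal to $\gamma C^1$, and put $y=\rho z'$. Then $\gamma y=\gamma^2\rho u=0$ and $\gamma^\dagger y=-\rho\gamma^\dagger z'=0$. Hence $\rho^\dagger y=0$ and $(y,y)=(z',\rho^\dagger y)=0$.
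\end{proof}

We apply the lemma to a divisor $D=\sum m_iD_i$, $m_i>0$, with simple normal crossing support in a regular scheme. Let $D^{(j)}$ be the disjoint union of the $j$-fold intersections of components, and let $D^{(0)}$ be the ambient scheme. Let $\rho_i$ be restriction from $D_I$ to $D_{I\cup\{i\}}$ with the usual \v Cech sign, and let $\gamma_i$ be the Gysin map with the same sign. For $\rho=\sum\sqrt{m_i}\,\rho_i$ and $\gamma=\sum\sqrt{m_i}\,\gamma_i$, transversal base change and the self-intersection formula give
\begin{equation}\label{eq:clifford}
\rho^2=0,\qquad \rho\gamma+\gamma\rho=\text{multiplication by }[D].
\end{equation}
When $D$ is a fibre, the class $[D]$ vanishes on $D^{(j)}$ for $j\ge1$.

\section{Positivity in characteristic $p$}\label{sec:pos}

In this section varieties are smooth, projective and connected over $k=\overline{\mathbf F}_p$. We write $H$ for cohomology with coefficients in $F=\overline\Q_\ell$. An \emph{algebraic class} is a $\Q$-linear combination of cycle classes, and ample classes have rational coefficients. We use two theorems: hard Lefschetz \cite[Th\'eor\`eme~4.1.1]{Del80}, and the algebraicity of the K\"unneth projectors over $k$ \cite{KM74}.

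\subsection{An obstruction to imaginary eigenvalues}

\begin{lemma}\label{lem:core}
Let $L$ be an ample class on $X$, and let $0\ne v\in H^{\dim X-\delta}(X)$ be primitive, with $\delta\ge1$. Let $\eta$ be an algebraic class of codimension $\delta$ with $\eta v=\theta L^\delta v$, where $\theta\in F$. Then $\theta^2$ is not a negative rational number.
\end{lemma}

\begin{proof}
\textit{Step 1. Markings.} A \emph{marking of depth $e$} on a variety $Y$ consists of a graded $\Q$-algebra $S$ of algebraic classes and nonzero classes $v\in H^{\dim Y-e}(Y)$ and $u\in H^{\dim Y+e}(Y)$ such that $S^ev\subset Fu$ and $S^jv=0$ for $j>e$. Write $sv=\lambda(s)u$ for $s\in S^e$. For $\omega\in S^1$ put $\operatorname{vol}(\omega)=\lambda(\omega^e)/e!$. By hard Lefschetz,
\begin{equation}\label{eq:vol}
\operatorname{vol}(\omega)\ne0\qquad\text{for every ample }\omega\in S^1 .
\end{equation}
A product of marked varieties is marked, and $\operatorname{vol}(\omega\boxplus\omega')=\operatorname{vol}(\omega)\operatorname{vol}(\omega')$.

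Let $E$ be a vector bundle of rank $r+1$ on $Y$ with Chern classes in $S$. Let $\pi:\PP(E)\to Y$ be the bundle of rank one quotients, with tautological class $\xi$. By the projective bundle formula, $(S[\xi],\pi^*v,\xi^r\pi^*u)$ is a marking of depth $e+r$ with functional $\lambda\circ\pi_*$. Recall that
\[
\sum_j\pi_*\xi^{r+j}=\exp\Bigl(\sum_{j\ge1}(j-1)!\operatorname{ch}_j(E)\Bigr).
\]
The hypotheses say that $(\Q[L,\eta],v,L^\delta v)$ is a marking of depth $\delta$ on $X$. Suppose that $\theta^2\in\Q_{<0}$. We shall contradict \eqref{eq:vol}.

\textit{Step 2. A volume with varying argument.} Every vector bundle $E$ on $X$ has a complement $E'$ with $[E]+[E']\in\mathbf Z[\mathcal O]$ in $K_0(X)$. Indeed, $E$ is a quotient of some $\mathcal O(-m)^{\oplus a}$, which is a subbundle of a trivial bundle. The Chern character is rationally surjective onto the algebraic classes. So there are bundles $E_\pm$ of the same rank $r+1$ with $\operatorname{ch}(E_\pm)=r+1\pm M\eta$ for some integer $M>0$.

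For small rational $\alpha>0$ the class $L+\alpha\xi_\pm$ is ample on $\PP(E_\pm)$. Its volume is $c'\alpha^r(1\pm c\theta\alpha^\delta)$, with positive rational constants $c,c'$. Fix such an $\alpha$. On $Y=\PP(E_+)\times\PP(E_-)$ the class
\[
\omega_s=(L+(\alpha+s)\xi_+)\boxplus(L+(\alpha-s)\xi_-)
\]
is ample for all small rational $s$. The polynomial $\psi(s)=\operatorname{vol}(\omega_s)/\operatorname{vol}(\omega_0)$ has coefficients in the imaginary quadratic field $\Q(\theta)$. It satisfies
\[
\psi(0)=1,\qquad \overline{\psi(s)}=\psi(-s),\qquad
\psi'(0)=\frac{2c\delta\alpha^{\delta-1}\theta}{1-c^2\theta^2\alpha^{2\delta}} .
\]
Embed $\Q(\theta)$ in $\mathbb C$ so that $\psi'(0)=i\kappa$ with $\kappa>0$.

\textit{Step 3. Amplification.} Let $A$ be the square of an elliptic curve, marked by its algebraic classes and $v=1$. A positive definite symmetric rational $2\times2$ matrix defines an ample class on $A$ whose volume is the determinant. Fix a rational $a\in(0,1)$, and let $\mu_t$ be the class of $\left(\begin{smallmatrix}1&at\\at&a\end{smallmatrix}\right)$ for $-1\le t\le1$.

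Fix a rational $\tau>0$ and a large integer $n$. On $Y^n\times A$, of depth $e$, say, consider the ample classes $\Omega_t=\omega_{\tau t/n}^{\boxplus n}\boxplus\mu_t$. They depend affinely on $t$. Choose line bundles $\mathcal L_\pm$ with classes $m\Omega_{\pm1}$ for an integer $m>0$. On $\PP(\mathcal L_+\oplus\mathcal L_-)$ the class $\xi$ is ample, and
\[
\pi_*\xi^{e+1}=m^e\sum_{j=0}^e\Omega_1^j\Omega_{-1}^{e-j}=\frac{m^e(e+1)}2\int_{-1}^1\Omega_t^e\,dt .
\]
By \eqref{eq:vol}, the number
\[
f_n(a)=\int_{-1}^1\psi(\tau t/n)^n(1-at^2)\,dt
\]
is nonzero for every rational $a\in(0,1)$. The function $f_n$ is affine in $a$. Its coefficients are real elements of $\Q(\theta)$, hence rational. As $n\to\infty$, it tends to $\int_{-1}^1\cos(\kappa\tau t)(1-at^2)\,dt$.

Choose $\tau$ with $\kappa\tau$ slightly larger than $\pi$. Then the limit is negative at $a=0$ and close to $4/\pi^2$ at $a=1$. For large $n$, therefore, $f_n$ has a rational zero in $(0,1)$. This is a contradiction.
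\end{proof}

\subsection{Motivated classes}
The \emph{motivated classes} form the smallest system of $\Q$-subspaces of the even cohomology of varieties with the following properties. It contains the algebraic classes and the classes of the inverses of all isomorphisms $L^{d-n}:H^n\to H^{2d-n}$. It is stable under exterior products and algebraic correspondences. Motivated correspondences can be composed, and $\Lambda$ and $w$ are motivated \cite[\S1.4]{Kle68}.

\begin{definition}
A \emph{signed variety} consists of a variety $X$, an ample class $L$, a finite group $G$, and a character $\sigma:G\to\{\pm1\}$. The group $G$ acts on $H^*(X)$ through algebraic correspondences, by graded algebra automorphisms that fix $L$. We require that the $\sigma$-eigenspace be nonzero. Its nonzero piece $V$ of smallest degree is the \emph{lowest piece}.
\end{definition}

The group $G$ preserves the trace and commutes with $\mathfrak{sl}_2$. If $V$ has degree $m=\dim X-\delta$, then $V$ is primitive and $L^\delta V$ is the $\sigma$-eigenspace in degree $m+2\delta$. The form $b$ is nondegenerate on $V$. It equals $\pm\int L^\delta xy/\delta!$ there, so it is algebraic. A product of signed varieties is signed, and its lowest piece is the tensor product of the lowest pieces.

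For any $(X,L)$, the group $\{\pm1\}^r\rtimes\mathfrak S_r$ acts on $H^*(X^r)$ by the parity operators of the factors and by permutations. The spaces of alternating tensors $\bigwedge^rH^{\mathrm{even}}(X)$ and $\bigwedge^rH^{\mathrm{odd}}(X)$ are eigenspaces for characters of this group. Put
\[
U_n=\bigoplus_{j\le n,\ j\equiv n\,(2)}H^j(X).
\]
Taking $r=\dim U_n$ shows that the line $\det U_n$ is a lowest piece. It has even degree, since the odd Betti numbers are even. If $H^n(X)\ne0$, taking $r=1+\dim U_{n-2}$ shows that $\det U_{n-2}\wedge H^n(X)$ is a lowest piece.

\begin{lemma}\label{lem:clear}
Let $z$ be a motivated class on $X$. There is a signed variety $Y$ whose lowest piece is a line $Fe$ of even degree, and an algebraic correspondence $\Gamma$ from $Y\times Y$ to $X$, such that $\Gamma(e\otimes e)=b(e,e)\,z$.
\end{lemma}

\begin{proof}
The classes with this property include the algebraic ones and are stable under algebraic correspondences. Taking products of signed varieties shows that they are stable under exterior products. The same holds for sums, because $b$ is algebraic on each lowest piece.

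It remains to treat the inverse of $L^{d-n}$, where $n\le d=\dim X$. Let $q$ be the orthogonal sum of the algebraic forms $\int L^{d-j}xy$ on the summands $H^j(X)$ of $U_n$. On each Lefschetz component, $q$ is a nonzero rational multiple of $b$. So $\det q$ is a nonzero rational multiple of $\det b$.

Let $e$ span $\det U_n\subset U_n^{\otimes r}$. Contract the first $r-1$ factors of the two copies of $e$ in $e\otimes e$ by means of $q$. By Cramer's rule, the result is a nonzero rational multiple of $b(e,e)\,q^{-1}$. The component of $q^{-1}$ in $H^n\otimes H^n$ is the required class, up to sign.
\end{proof}

\begin{proposition}\label{prop:semireal}
For finitely many homogeneous motivated classes $z_j$ on varieties $X_j$ with ample classes $L_j$, one has $1+\sum_jb(z_j,z_j)\ne0$.
\end{proposition}

\begin{proof}
Suppose that the sum vanishes.

\textit{Step 1. Reduction to one class.} On $\PP^1$ with an ample class of degree $c$, we have $b(1,1)=c$ and $b(\mathrm{pt},\mathrm{pt})=1/c$. By taking exterior products with such classes, we may arrange that all $z_j$ have the same degree $2n>0$ and that $b(1,1)=1$ on every $X_j$. This multiplies each $b(z_j,z_j)$ by a positive rational number. Since a positive rational number is a sum of squares, we can restore the relation by replacing each $z_j$ with several rational multiples of it. By \eqref{eq:mult}, the class $z=\sum_j\mathrm{pr}_j^*z_j$ on $X=\prod_jX_j$ then satisfies $b(z,z)=-1$.

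\textit{Step 2. Two lowest pieces.} Choose $e$ and $\Gamma$ for $z$ as in Lemma~\ref{lem:clear}. Let $e'$ span $\det U_{2n-2}$. Let $g=1\otimes\mathrm{pt}-\mathrm{pt}\otimes1$, an algebraic class of positive norm that spans the lowest piece $\bigwedge^2H^*(\PP^1)$. The spaces
\[
V_1=Fx,\quad x=e\otimes g^{\otimes n}\otimes e',\qquad V_2=e\otimes\bigl(e'\wedge H^{2n}(X)\bigr)
\]
are the lowest pieces of signed varieties $(Y_i,L_i,G_i,\sigma_i)$. They have the same even degree $m>0$, so each $\sigma_i$ is nontrivial. The vector $y=e\otimes(e'\wedge z)\in V_2$ satisfies $b(y,y)=-c\,b(x,x)$ with $c\in\Q_{>0}$.

For $y'=e\otimes y''\in V_2$ we have $b(y,y')=b(e'\wedge\Gamma(e\otimes e),y'')$. The right side is obtained from $x\otimes y'$ by an algebraic correspondence. Hence there is an algebraic class $\eta$ on $Y_1\times Y_2$ with
\[
\int\eta\cdot(x\otimes y')=b(y,y')\qquad(y'\in V_2).
\]
It has codimension $\delta=\dim Y_1+\dim Y_2-m\ge1$. After averaging, $\eta$ transforms under $G_1\times G_2$ by $(\sigma_1,\sigma_2)$.

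\textit{Step 3. An imaginary eigenvalue.} Let $G=\{(g_1,g_2)\mid\sigma_1(g_1)=\sigma_2(g_2)\}$, with the character $\sigma_1=\sigma_2$. This makes $Y_1\times Y_2$ a signed variety with ample class $L=L_1\boxplus L_2$. Its lowest piece is the orthogonal sum
\[
V=(V_1\otimes1)\oplus(1\otimes V_2).
\]
The class $\eta$ is $G$-invariant. So there is an endomorphism $T$ of $V$ with $\eta v=L^\delta Tv$, and $\int\eta vv'=\pm\delta!\,b(Tv,v')$ with a fixed sign.

The characters of $G_1\times G_2$ show that $\int\eta vv'=0$ if $v$ and $v'$ lie in the same summand. It follows that
\[
T(x\otimes1)=c_1\,(1\otimes y),\qquad T(1\otimes y)=c_2\frac{b(y,y)}{b(x,x)}\,(x\otimes1),
\]
where $c_1,c_2$ are nonzero rational numbers of the same sign. Thus $T$ has an eigenvalue $\theta$ with $\theta^2=-cc_1c_2$. This contradicts Lemma~\ref{lem:core}.
\end{proof}

\subsection{A polarized specialization}

\begin{theorem}\label{thm:real}
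There are a real closed field $\mathbf R$ and a Weil cohomology $\bH$ over $k$, with coefficients in $\mathbf C=\mathbf R(i)$, having the following properties.
\begin{enumerate}
\item Each $\bH^*(X)$ carries an antilinear operator $J$ that is multiplicative and commutes with pullbacks. For every ample class, $\bH^*(X)$ is a Lefschetz module polarized by $J$.
\item Every Chow motive has the same Betti numbers for $\bH$ as for $H$. In each degree, the rank of a morphism of Chow motives on $\bH$ is at most its rank on $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textit{Step 1. Coordinates.} For each triple $a=(X,L,n)$, choose a $\Q(i)$-vector space $S_a$ of dimension $\dim H^n(X)$. Give it a $(-1)^n$-symmetric form $b$ and an antilinear operator $J$ with
\[
J^2=(-1)^n,\qquad b(Jx,Jy)=\overline{b(x,y)},\qquad b(x,Jx)>0\quad(x\ne0).
\]
The automorphism group $G_a$ of these data is a $\Q$-form of an orthogonal or symplectic group. Its real points are compact and Zariski dense. Put $G=\prod_aG_a$. Fix $\Q(i)\subset F$ and isometries $S_a\otimes_{\Q(i)}F\simeq H^n(X)$.

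A \emph{word} is a tensor product $T=S_{a_1}\otimes\dots\otimes S_{a_r}$ of even total degree. The $\Q$-space $T^J$ is positive definite, and $T^J\otimes_\Q F$ is a K\"unneth component of the cohomology of a product. We may therefore speak of its motivated elements. They include $1$ and the tensors $b^{-1}$. They are stable under tensor products, permutations of factors, and contractions with $b$.

For each word $T$ and each motivated $z\in T^J\otimes F$, take one copy of the affine space $T^J$. Let $\mathcal O$ be the coordinate ring over $\Q$ of the product of all these copies. The family of all $z$ is an $F$-point of this product. Let $I\subset\mathcal O$ be the ideal of polynomials that vanish on its $G(F)$-orbit.

\textit{Step 2. The element $-1$ is not a sum of squares in $\mathcal O/I$.} Modulo $I$, a product of coordinates of $z$ and $z'$ is a linear form in the coordinates of $z\otimes z'$. Suppose that $-1$ is a sum of squares. Then there are a finite sum $E$ of spaces $T^J$, a tuple $z\in E\otimes F$ of motivated classes, and vectors $u_j\in E$ such that
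\[
1+\sum_jb(u_j,gz)^2=0\qquad\text{for all }g\in G(F).
\]
Let $A\in\operatorname{End}(E)$ be the $G$-invariant part of the operator $\sum_jb(u_j,-)u_j$. Then $1+b(z,Az)=0$. The operator $A$ is rational. It is positive semidefinite, being an average over a compact group. So $A$ is a totally nonnegative element of $\Q[A]$, which is a product of totally real fields. Hence $A=\sum_jB_j^2$ with $B_j\in\Q[A]$.

The $B_j$ are self-adjoint and commute with $G$. By the first fundamental theorem for orthogonal and symplectic groups, they are rational linear combinations of composites of permutations, contractions and insertions of $b^{-1}$. The components of $B_jz$ are therefore motivated, and $1+\sum_jb(B_jz,B_jz)=0$. This contradicts Proposition~\ref{prop:semireal}.

\textit{Step 3. The cohomology theory.} By Step~2 there is a homomorphism from $\mathcal O/I$ to a real closed field $\mathbf R$. It assigns to each motivated $z\in T^J\otimes F$ an element $z_{\mathbf R}\in T^J\otimes\mathbf R$. This assignment is $\Q$-linear, fixes $1$ and $b^{-1}$, and respects tensor products, permutations and contractions. Indeed, each of these compatibilities is a $G$-equivariant polynomial identity over $\Q$.

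Put $\bH^n(X)=S_{(X,L,n)}\otimes_{\Q(i)}\mathbf C$. Use $b$ to view multilinear maps as tensors. The following maps are then motivated tensors: cup products, pullbacks, traces, cycle classes, the K\"unneth isomorphisms and their inverses, the operators $\Lambda$ and $w$, and the identity maps between the spaces attached to two different ample classes on $X$. Their specializations commute with $J$ and satisfy all the identities that hold in $H$.

The last of these maps identify the spaces attached to different $L$, and the others make $\bH$ a Weil cohomology with hard Lefschetz. The formula defining the Hodge form is one of the identities. So the Hodge form of $L$ is the given form on $S_{(X,L,n)}$, which proves (1).

The exterior powers of a matrix of algebraic correspondences have motivated entries, so their vanishing is preserved. Thus ranks can only decrease. Applying this to an idempotent and to its complement gives the equality of Betti numbers in (2).
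\end{proof}

\section{Nearby cycles and tight motives}\label{sec:nearby}

\subsection{The motivic formalism}
Write $\mathrm{DM}$ for constructible motives with rational coefficients \cite{CD19}, and $h(X)$ for the cohomological motive of $X$. The weight complex functor $t:\mathrm{DM}(k)\to K^b(\mathrm{Chow}(k))$ is exact and symmetric monoidal \cite{Bon10,Aok20}. Put
\[
\bH^{a,b}(M)=H^a\bigl(\bH^b(tM)\bigr),
\]
and define $H^{a,b}(M)$ in the same way from $\ell$-adic cohomology. These functors send triangles to long exact sequences in $a$. They satisfy the K\"unneth formula, with parity $a+b$. We have $\bH^{a,b}(M(-1))=\bH^{a+2,b-2}(M)$.

We use the following facts about motivic nearby cycles; see \cite[\S\S10--11]{Ayo14} and \cite[\S4]{BGV}. A \emph{semistable model} means a projective strictly semistable model over the ring of integers of a finite extension of $K$.
\begin{enumerate}
\item[($\Psi$1)] There is an exact symmetric monoidal functor $\Psi:\mathrm{DM}(\Kb)\to\mathrm{DM}(k)$, with a natural transformation $N:\Psi\to\Psi(-1)$ that satisfies the Leibniz rule.
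\item[($\Psi$2)] Let $\mathcal Y$ be a semistable model of $Y$, and let $i$ and $j$ be the inclusions of its special and generic fibres. The fibre of $N$ on $\Psi h(Y)$ is $\chi(\mathcal Y)=R\Gamma(\mathcal Y_k,i^*j_*\mathbf 1)$. The maps $h(\mathcal Y_k)\to\chi(\mathcal Y)\to\Psi h(Y)$ respect products, first Chern classes, and pullbacks by morphisms of models.
\item[($\Psi$3)] The $\ell$-adic realization of $(\Psi,N)$ is the usual nearby cycle functor with its monodromy, up to a nonzero scalar in $N$.
\end{enumerate}
The weight spectral sequence degenerates at $E_2$ because of Frobenius weights. So ($\Psi$3) identifies $H^{a,b}(\Psi h(X))$ with $\mathrm{gr}^W_bH^{a+b}(X,F)$, compatibly with $N$.

For a Chow motive $M$ over $\Kb$, we abbreviate $\bH^{a,b}(\Psi M)$ to $\bH^{a,b}(M)$, and write $\bH(M)$ for the sum over all $a,b$. We do the same for $H$, and write $\bH(X)$ for $\bH(h(X))$. Thus $\bH$ is a tensor functor on Chow motives over $\Kb$. Algebraic correspondences preserve the index $a$ and commute with $N$. Algebraic classes have $a=0$ and are killed by $N$.

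\subsection{Monodromy on $\bH$}
Let $\mathcal Y$ be a semistable model of a connected variety $Y$ of dimension $d$, with an ample line bundle $\mathcal L$. Write $Y^{(j)}$ for the union of the $j$-fold intersections in $\mathcal Y_k$, as in Section~\ref{sec:prelim}. By \eqref{eq:clifford}, Lemma~\ref{lem:kahler}(1) applies to $C^j=\bH^*(Y^{(j+1)})$. So the algebra
\[
B(\mathcal Y)=\ker\bigl(\rho:\bH^*(Y^{(1)})\to\bH^*(Y^{(2)})\bigr)\big/\gamma\rho\,\bH^*(Y^{(1)})
\]
is a polarized module of dimension $d$. Its operator $J$ commutes with pullbacks by morphisms of models.

\begin{proposition}\label{prop:B}
\leavevmode
\begin{enumerate}
\item There is a natural isomorphism of algebras from $B(\mathcal Y)$ onto the kernel of $N$ in $\bH^{0,*}(Y)$. It preserves the traces.
\item The map $N:\bH^{-1,b}(Y)\to\bH^{1,b-2}(Y)$ is surjective for every $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
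Consider the localization triangle $R\Gamma(\mathcal Y_k,i^!\mathbf 1)\to h(\mathcal Y_k)\to\chi(\mathcal Y)$. By descent for closed coverings, the weight complex of $h(\mathcal Y_k)$ is the \v Cech complex $h(Y^{(1)})\to h(Y^{(2)})\to\cdots$, in degrees $\ge0$. By duality and absolute purity, the weight complex of the first term is
\[
\cdots\to h(Y^{(2)})(-2)[-4]\to h(Y^{(1)})(-1)[-2],
\]
in degrees $\le0$. In degree zero, the map between these complexes is the Gysin map into $\mathcal Y$ followed by restriction. By \eqref{eq:clifford} it equals $-\gamma\rho$. The long exact sequence therefore gives $\bH^{0,*}(\chi(\mathcal Y))=B(\mathcal Y)$. From ($\Psi$2) we obtain the exact sequence
\[
\bH^{-1,b}(Y)\xrightarrow{N}\bH^{1,b-2}(Y)\to B^b(\mathcal Y)\to\bH^{0,b}(Y)\xrightarrow{N}\bH^{2,b-2}(Y).
\]

It suffices to show that the algebra map $B(\mathcal Y)\to\bH^{0,*}(Y)$ preserves traces, for it is then injective by Poincar\'e duality in $B(\mathcal Y)$. The special fibre is connected, so $B^0(\mathcal Y)$ and its dual $B^{2d}(\mathcal Y)$ are lines. The latter is spanned by $c_1(\mathcal L)^d$. On both sides the trace of this class is the degree of $\mathcal L$.
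\end{proof}

\begin{proposition}\label{prop:wm}
For every Chow motive $M$ over $\Kb$ and every $a\ge0$, the map $N^a:\bH^{-a,b}(M)\to\bH^{a,b-2a}(M)$ is bijective.
\end{proposition}

\begin{proof}
By de Jong's theorem \cite[Theorem~6.5]{Jon96}, $M$ is a summand of a sum of twists of motives of varieties with semistable models. So Proposition~\ref{prop:B}(2) holds for every $M$.

Decompose $\bH(M)$ into bigraded Jordan blocks for $N$. A block occupies the values $a=c-r,c-r+2,\dots,c+r$. Call $c$ its centre and $r$ its radius. We must show that every centre is zero. By the surjectivity just noted, no block of any Chow motive begins at $a=1$.

Let $E$ be an elliptic curve with multiplicative reduction. Since $\operatorname{Sym}^3h^1(E)=0$, we have $\dim\bH(h^1(E))\le2$. By Theorem~\ref{thm:real}(2), $\dim\bH^{a,b}\ge\dim H^{a,b}$ for every motive. So $\bH(h^1(E))$ consists of two lines, with $a=-1$ and $a=1$. They form a single block, of centre $0$ and radius $1$. Hence $\bH(h^1(E)^{\otimes n})$ has a block of centre $0$ and radius $n$.

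Suppose that $\bH(M)$ has a block of centre $c>0$ and radius $r$, and take $n=r+c-1$. By the Clebsch--Gordan rule, $\bH(M\otimes h^1(E)^{\otimes n})$ has a block of centre $c$ and radius $c-1$. This block begins at $a=1$, a contradiction. Applying the argument to the dual of $M$ excludes $c<0$.
\end{proof}

\subsection{Tight motives}
The terms of $t\Psi M$ have the same dimensions for $\bH$ as for $H$, and the differentials have ranks for $\bH$ at most those for $H$. Hence $\dim\bH^{a,b}(M)\ge\dim H^{a,b}(M)$, and the two Euler characteristics agree.

\begin{definition}
A Chow motive $M$ over $\Kb$ is \emph{tight} if $\dim\bH(M)=\dim H(M)$. A smooth projective variety is tight if its motive is.
\end{definition}

Equivalently, every differential of $t\Psi M$ has the same rank for $\bH$ as for $H$. Tight motives are stable under sums, summands, twists and tensor products.

\begin{proposition}\label{prop:tight}
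Let $X$ be a tight variety.
\begin{enumerate}
\item $X$ satisfies the weight--monodromy conjecture.
\item A homologically trivial algebraic cycle on $X$ has class zero in $\bH(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a map of complexes $u:(P,\partial)\to(P',\partial')$, the induced map on the $a$-th cohomology has rank
\[
\rk\begin{pmatrix}\partial^a&0\\u^a&\partial'^{\,a-1}\end{pmatrix}-\rk\partial^a-\rk\partial'^{\,a-1}.
\]
Suppose that $P$ and $P'$ are shifts or twists of the weight complexes of nearby cycles of tight motives. Then the last two terms are the same for $\bH$ and $H$. By Theorem~\ref{thm:real}(2), the rank of the induced map for $\bH$ is at most its rank for $H$. Applying this to a cycle gives (2). Applying it to $N^a$ and using Proposition~\ref{prop:wm} gives (1).
\end{proof}

\begin{lemma}\label{lem:examples}
The following motives are tight.
\begin{enumerate}
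\item Finite dimensional motives.
\item Motives generated by surfaces.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a motive is a sum $M_+\oplus M_-$ with $\bigwedge^{n_++1}M_+=0$ and $\operatorname{Sym}^{n_-+1}M_-=0$, where $n_\pm=\dim H(M_\pm)$ \cite{Kim05}. These identities hold for the super vector spaces $\bH(M_\pm)$, and force $\dim\bH(M_\pm)\le n_\pm$.

(2) By alterations, it suffices to treat a surface $Y$ with a semistable model $\mathcal Y$. The weight complex of $R\Gamma(\mathcal Y_k,i^!\mathbf 1)$ contributes only in degrees $b\ge2$. Induction on $b$, using the triangle for $N$, shows that $\bH^{a,b}(Y)=\bH^{a,b}(h(\mathcal Y_k))$ for $b\le1$. The same holds for $H$.

These groups vanish for $b<0$. For $b=0$ they are computed by a complex of $\Q$-vector spaces. For $b=1$ they are computed by a complex of Albanese varieties in the semisimple category of abelian varieties up to isogeny. Thus $\dim\bH^{a,b}(Y)=\dim H^{a,b}(Y)$ for $b\le1$.

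By Proposition~\ref{prop:wm}, the only other nonzero group with $a+b\le1$ is $\bH^{-1,2}(Y)\simeq\bH^{1,0}(Y)$. It also has the right dimension, by Grothendieck's weight--monodromy theorem for $H^1$. So the dimensions agree in total degrees $\le1$. They agree in total degrees $\ge3$ by Poincar\'e duality, and in total degree $2$ by the Euler characteristic.
\end{proof}

\section{Degenerations in characteristic zero}\label{sec:deg}

All varieties in this section are defined over $\Kb\simeq\mathbb C$.

\subsection{Restriction to a smooth fibre}
Let $W\to C$ be a family. The curve $C$ is tight, so by Proposition~\ref{prop:tight}(2) all fibres have the same class $\varphi\in\bH(W)$. This class restricts to zero on any smooth projective variety that maps into a fibre.

\begin{lemma}\label{lem:fibre}
Let $z$ be an algebraic class in $\bH(W)$ with $\varphi z=0$. Then $z$ restricts to zero on every smooth fibre $W_t$.
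\end{lemma}

\begin{proof}
Apply \cite[Theorem~6.5]{Jon96} to a projective model of $W$ and the closure of $W_t$. We obtain an alteration $g:W'\to W$ and a semistable model of $W'$ with the following property. The divisor $E=g^*W_t=\sum m_iE_i$ has simple normal crossing support, and the closures of its strata are semistable models of these strata.

Fix an ample line bundle on the model of $W'$. For $j=0,1,2$, let $C^j$ be the sum of the polarized modules $B$ attached to the components of $E^{(j)}$, where $E^{(0)}=W'$. By Proposition~\ref{prop:B}(1), $C^j$ is the kernel of $N$ in $\bH^{0,*}(E^{(j)})$. So the restriction and Gysin maps preserve the spaces $C^j$. They are transposes of each other, and they satisfy \eqref{eq:clifford} with $[E]=g^*\varphi$. The restriction maps commute with $L$ and $J$.

We have $g^*z\in C^0$ and $\gamma\rho\,g^*z=g^*(\varphi z)=0$. By Lemma~\ref{lem:kahler}(2), there is $u\in C^1$ such that $x=g^*z-\gamma u$ restricts to zero on every $E_i$.

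Let $g_i:E_i\to W_t$ be the induced maps. The refined pullback of $W'$ along $W_t\subset W$ is the cycle $\sum m_iE_i$. Hence
\[
(g_*x)|_{W_t}=\sum_im_i\,g_{i*}(x|_{E_i})=0 .
\]
The class $g_*\gamma u$ is a Gysin image from $W_t$. It restricts to zero on $W_t$, since the normal bundle is trivial. Therefore $\deg(g)\,z|_{W_t}=0$.
\end{proof}

\subsection{Tightness of nearby fibres}
Recall that a variety satisfies the \emph{Lefschetz standard conjecture} if its operator $\Lambda$ is algebraic. This holds for surfaces and is stable under products. In characteristic zero it implies that homological and numerical equivalence agree \cite{Kle68}. By \cite{Jan92}, varieties satisfying this conjecture therefore generate a semisimple tensor category of homological motives.

\begin{theorem}\label{thm:inherit}
Let $\mathcal X\to C$ be a family with a semistable fibre $\mathcal X_s$ whose strata are tight. Suppose either that $\mathcal X_s$ is smooth, or that its strata satisfy the Lefschetz standard conjecture. Then every smooth fibre $\mathcal X_t$ is tight.
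\end{theorem}

\begin{proof}
\textit{Step 1. A class that detects tightness.} Let $b_+$ and $b_-$ be the sums of the even and of the odd Betti numbers of $\mathcal X_t$. Let $\lambda$ be the rectangular partition with $b_++1$ rows and $b_-+1$ columns, and put $n=|\lambda|$. The Schur functor $S_\lambda$ kills a super vector space of dimension $(m_+|m_-)$ exactly when $m_+\le b_+$ and $m_-\le b_-$ \cite[Corollaire~1.9]{Del02}.

The central idempotent of $\Q[\mathfrak S_n]$ attached to $\lambda$ defines a combination of graphs of permutations. This is a cycle on the $2n$-fold fibre power $P$ of $\mathcal X$ over the smooth locus of the family. It is homologically trivial on every smooth fibre. If its class in $\bH(\mathcal X_t^{2n})$ vanishes, then $S_\lambda\bH(\mathcal X_t)=0$, and so $\mathcal X_t$ is tight.

\textit{Step 2. A model of the fibre power.} Over a neighbourhood of $s$, the full fibre power of $\mathcal X$ is a toroidal embedding without self-intersection. Its strata over $s$ are the products of open strata of $\mathcal X_s$. Resolve it toroidally over $s$ \cite[Chapter~II]{KKMS} and arbitrarily over the other singular fibres. This gives a family $W\to C$ extending $P$, in which $W_s=\sum m_iD_i$ has simple normal crossing support. Put $D=\coprod D_i$, and let $\nu:D\to W$ be the natural map.

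Each $D_i$ is a disjoint union of torsors under split tori over products of open strata of $\mathcal X_s$. By localization, $h(D)$ lies in the thick subcategory generated by the twists of motives of products of strata of $\mathcal X_s$. The heart of the weight structure on this subcategory consists of the summands of sums of these Chow motives \cite{Bon10}. So $h(D)$ is such a summand. In particular, $D$ is tight.

Let $z$ be the closure in $W$ of the cycle of Step~1.

\textit{Step 3. An algebraic correction.} We claim that there is an algebraic cycle $y$ on $D$ such that $\nu^*(z-\nu_*y)$ is homologically trivial. If $\mathcal X_s$ is smooth, take $y=0$.

Otherwise, work in complex cohomology. Here $[W_s]\,z=[W_t]\,z=0$. Apply Lemma~\ref{lem:kahler}(2) to $W$ and the strata of $W_s$. It shows that $\nu^*z$ lies in the image of $\iota=\nu^*\nu_*$ on $H^*(D,\mathbb C)$. By Step~2 and the Lefschetz hypothesis, $\iota$ is a morphism in a semisimple category of homological motives. So there is an algebraic correspondence $\iota'$ with $\iota\iota'\iota=\iota$ on cohomology. The cycle $y=\iota'(\nu^*z)$ has the required property.

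\textit{Step 4. Conclusion.} Since $D$ is tight, Proposition~\ref{prop:tight}(2) gives $\nu^*(z-\nu_*y)=0$ in $\bH(D)$. Since $\varphi=\sum m_i[D_i]$, the projection formula gives $\varphi\,(z-\nu_*y)=0$ in $\bH(W)$. Moreover $\varphi\,\nu_*y=\nu_*(\nu^*\varphi\cdot y)=0$. Hence $\varphi z=0$. By Lemma~\ref{lem:fibre}, the class of $z$ vanishes on $W_t=\mathcal X_t^{2n}$. Step~1 completes the proof.
\end{proof}

\subsection{Proof of the main theorems}
Fix $\ell\neq p$. Any two deformation equivalent varieties are joined by a chain of smooth projective families over curves. Each of these can be compactified to a family in our sense. By the smooth case of Theorem~\ref{thm:inherit}, tightness is invariant under deformation.

\begin{proof}[Proof of Theorem~\ref{thm:kimura}]
By Lemma~\ref{lem:examples}(1) and deformation invariance, $X_{\Kb}$ is tight. Apply Proposition~\ref{prop:tight}(1).
\end{proof}

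\begin{proof}[Proof of Theorem~\ref{thm:main}]
The strata are tight by Lemma~\ref{lem:examples}(2). Their homological motives lie in the semisimple category generated by surfaces, where the Lefschetz isomorphisms are invertible. So the strata satisfy the Lefschetz standard conjecture. By Theorem~\ref{thm:inherit} and deformation invariance, $X_{\Kb}$ is tight. Apply Proposition~\ref{prop:tight}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
(1) A uniruled threefold is the image of a variety obtained from $S\times\PP^1$, for a surface $S$, by blowing up points and smooth curves. Its motive is therefore generated by surfaces. All other strata have dimension at most two. So Theorem~\ref{thm:main} applies.

(2) After a finite base change we may assume that the degenerate fibre is semistable \cite{KKMS}. By the Clemens--Schmid sequence, a nonzero holomorphic $3$-form on one of its components would give a generator of $F^3_{\lim}$ killed by $N_s$. So no component carries such a form.

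We show that every component is uniruled; compare \cite[\S1]{KLSV18}. The semistable minimal model program \cite{Fuj11} produces a dlt model whose canonical class is trivial near the fibre. The components that it contracts are uniruled. If the new fibre were irreducible, it would have canonical singularities and trivial canonical class, and its resolution would carry a $3$-form. So the new fibre is reducible. By adjunction, the anticanonical class of each of its components is represented by a nonzero effective divisor. These components are thus uniruled as well, and (1) applies.
\end{proof}

\subsection{Examples}

\begin{example}[Calabi--Yau threefolds]
Theorem~\ref{thm:three}(2) applies to every family of Calabi--Yau threefolds with a point of maximally unipotent monodromy on $H^3$, which is the usual setting of mirror symmetry. It needs no presentation of the threefolds as complete intersections. Theorem~\ref{thm:three}(1) applies to every projective smoothing, with smooth total space, of a normal crossing union of blown up Fano threefolds. In both cases the conjecture holds for every smooth member of the deformation class, over every $p$-adic field.
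\end{example}

\begin{example}[Threefolds of general type]
Let $A$ be a smooth projective fourfold, and let $L$ be a very ample line bundle whose general section is uniruled. A general pencil through the union of $m$ general sections of $L$ has a semistable model whose components are birational to these sections. By Theorem~\ref{thm:three}(1), every smooth member of $|mL|$ satisfies the conjecture. For large $m$ these members are of general type.
\end{example}

\end{document}
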